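\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\wtK}{\widetilde{K}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\AV}{AV}
\DeclareMathOperator{\AC}{AC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}

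\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\begin{document}

\title[Theta lifts of full rank]{Theta lifts of full rank: associated cycles and exhaustion beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(G,G')$ be a real reductive dual pair of orthogonal--symplectic or quaternionic type, of arbitrary size, and let $\rho$ be an irreducible Harish-Chandra module of $G$. Suppose that a column can be added to one of the nilpotent orbits attached to $\rho^*$. Our first main result is that the full theta lift of $\rho$ has exactly one composition factor $\eta(\rho)$ of full rank. The map $\eta$ is injective, and it acts on associated cycles and isotropy characters by the geometric theta lift. Our second main result identifies the image of $\eta$, under a mild condition on the orbit, with the irreducible modules killed by a determinantal ideal. This extends Li's classification of low rank unitary representations to non-unitary modules and to ranks beyond the stable range. Finally we show that an irreducible unitary representation is of the form $\eta(\rho)$, up to a character, whenever the Jordan blocks of size one in its wave front set carry a semisimple group without compact factors.
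\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $(G,G')$ be one of the reductive dual pairs
\[
(\rO(p,q),\Sp(2n,\R)),\qquad (\Sp(p,q),\rO^*(2n)),
\]
taken in either order. Nothing is assumed about the sizes of the two members.

We use the notation of Loke and Ma \cite{LM}. Thus $K$ and $K'$ are maximal compact subgroups, $\fg=\fk\oplus\fp$ and $\fg'=\fk'\oplus\fp'$ are the complexified Cartan decompositions, and a tilde marks an inverse image in the metaplectic group. The Fock model is $\sY=\C[W]$, and $\wtK\wtK'$ acts on the constants by a character $\varsigma$. All modules are genuine. The full theta lift of an irreducible $(\fg,\wtK)$-module $\rho$ is
\[
\Theta(\rho)=(\sY\otimes\rho^*)_{\fg,\wtK}.
\]
It has finite length, and if it is nonzero it has a unique irreducible quotient $\theta(\rho)$ \cite{Howe}.

We write $\AV$ for the associated variety. The \emph{orbit data} of a module of finite length are the triples $(\cO_j,x_j,[\chi_j])$, where $\cO_j$ runs over the open orbits in its associated variety, $x_j\in\cO_j$, and $[\chi_j]$ is the isotropy character \cite{Vo}. Its associated cycle is $\AC=\sum_j(\dim\chi_j)[\overline{\cO_j}]$.

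Two theorems describe theta lifting in the stable range. Li \cite{Li1,Li2} showed that every irreducible unitary representation of low rank is a theta lift, up to a character. Loke and Ma computed the orbit data of $\Theta(\rho)$, and those of $\theta(\rho)$ for unitary $\rho$. They also observed that for other $\rho$ the module $\theta(\rho)$ can be smaller than the geometry predicts. We show that both theorems have versions without the stable range and without unitarity, once $\theta(\rho)$ is replaced by the right composition factor of $\Theta(\rho)$.

\subsection{}
Let $V$ and $V'$ be the standard modules of the complexifications of $G$ and $G'$, and put $r=\dim V$. We identify $\fg$ and $\fg'$ with their duals by the trace forms. The \emph{rank} of an element of $\fg'$ is its rank as an endomorphism of $V'$. The rank of a $(\fg',\wtK')$-module is the largest rank that occurs in its associated variety.

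The space $W$ is a subspace of $\Hom(V,V')$, and the moment maps are
\[
\fp\xleftarrow{\ \phi\ }W\xrightarrow{\ \phi'\ }\fp',\qquad \phi(w)=w^*w,\quad \phi'(w)=ww^*.
\]
Let $W^\circ$ be the set of injective maps in $W$, and put
\[
U=\phi(W^\circ),\qquad \Omega=\phi'(W^\circ).
\]
The set $U$ is open in $\fp$. In the stable range it is all of $\fp$.

By Lemma \ref{LA}, the $K_\C$-orbits $\cO$ in $U$ correspond bijectively to the $K'_\C$-orbits $\theta(\cO)=\phi'(\phi^{-1}(\cO)\cap W^\circ)$ in $\Omega$. On Young diagrams, $\theta$ adds a first column of length $\dim V'-r$. Let $w\in W^\circ$, $x=\phi(w)$ and $x'=\phi'(w)$. Each $k'\in K'_\C$ fixing $x'$ determines a unique $\alpha(k')\in K_\C$ such that $(\alpha(k'),k')$ fixes $w$. Following \cite{LM}, we set
\[
\theta(\cO,x,[\chi])=\bigl(\theta(\cO),\,x',\,[\varsigma\otimes(\varsigma\otimes\chi)\circ\alpha]\bigr).
\]

\begin{thmA}\label{TA}
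Let $\rho$ be an irreducible $(\fg,\wtK)$-module, and let $(\cO_j,x_j,[\chi_j])$ be the orbit data of $\rho^*$.
\begin{enumerate}
\item[(i)] If no $\cO_j$ lies in $U$, then every composition factor of $\Theta(\rho)$ has rank less than $r$.
\item[(ii)] If some $\cO_j$ lies in $U$, then $\Theta(\rho)$ has exactly one composition factor $\eta(\rho)$ of rank $r$. It has multiplicity one, and all other factors have smaller Gelfand--Kirillov dimension. The orbit data of $\eta(\rho)$ are the $\theta(\cO_j,x_j,[\chi_j])$ with $\cO_j\subset U$. In particular $\theta(\rho)\ne0$, and
\[
\AC(\eta(\rho))=\sum_{\cO_j\subset U}(\dim\chi_j)\,[\overline{\theta(\cO_j)}].
\]
\item[(iii)] If $\eta(\rho_1)\simeq\eta(\rho_2)$, then $\rho_1\simeq\rho_2$.
\end{enumerate}
\end{thmA}

We prove this in Section \ref{S33}.

In the stable range the formula for the orbit data is that of \cite[Theorem C]{LM}. Outside it, Barbasch, Ma, Sun and Zhu \cite{BMSZ} proved an upper bound for the associated cycle, with equality under convergence hypotheses; see also \cite{Zhu}. Gomez and Zhu \cite{GZ} proved a parallel transition formula for generalized Whittaker models. Geng and Wu \cite{GW} showed that the other distinguished factor, $\theta(\rho)$, has multiplicity one. The letter $\eta$ is taken from Gurevich and Howe \cite{GH}, who select the constituent of largest rank in the stable range over a finite field.

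The next result accounts for the observation of Loke and Ma recalled above.

\begin{corA}\label{CB}
Suppose $(G,G')$ is in the stable range with $G$ the smaller member. Then $\eta(\rho)$ is the unique irreducible submodule of $\Theta(\rho)$. Hence $\AC(\theta(\rho))=\theta(\AC(\rho^*))$ if and only if $\Theta(\rho)$ is irreducible.
\end{corA}

\subsection{}
We next determine the image of $\eta$. Fix $G'$ and $r$, and let $G$ vary over the partners of $G'$ with $\dim V=r$. Different signatures of $V$ count as different partners. The covers $\widetilde{G}'$ for these $G$ are isomorphic, and we identify them. This cover is the metaplectic group if $G'=\Sp(2n,\R)$ and $r$ is odd. Otherwise we twist by a fixed genuine character and regard genuine modules as modules of $G'$.

Let $J_r$ be the annihilator of $\sY$ in $\cU(\fg')$. It depends only on $\fg'$ and $r$. It quantizes the ideal of elements of rank at most $r$, and was studied by Levasseur and Stafford \cite{LS}. Let $X(G')$ be the character group of the component group of $G'$. It is trivial unless $G'$ is orthogonal.

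For nilpotent $x'\in\fp'$, the space $V'_1=\ker x'/(\ker x'\cap\im x')$ records the Jordan blocks of size one. It inherits a form and a Cartan involution, so it defines a real classical group $G'_1(x')$ of the same type as $G'$. Consider the following condition on $x'$.
\begin{itemize}
\item[$(\star)$] If $G'=\rO(p,q)$, then $G'_1(x')=\rO(a,b)$ with $a,b\ge1$. If $G'=\Sp(2n,\R)$ or $\rO^*(2n)$, then $V'_1\neq0$. If $G'=\Sp(p,q)$, nothing is required.
\end{itemize}
It holds for all nilpotent elements of rank $r$ if the inequalities defining the stable range are strict.

\begin{thmA}\label{TC}
The map $(G,\rho,\varepsilon)\mapsto\varepsilon\otimes\eta(\rho)$ is a bijection between the following two sets of isomorphism classes.
\begin{enumerate}
\item[(a)] Triples in which $G$ is a partner of $G'$ with $\dim V=r$, $\varepsilon\in X(G')$, and $\rho$ is an irreducible $(\fg,\wtK)$-module such that $\AV(\rho^*)$ has an open orbit $\cO\subset U$ with $\theta(\cO)$ satisfying $(\star)$.
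\item[(b)] Irreducible $(\fg',\wtK')$-modules killed by $J_r$ whose associated variety has an open orbit of rank $r$ satisfying $(\star)$.
\end{enumerate}
\end{thmA}

We prove this in Section \ref{S43}.

The theorem is a counterpart for Harish-Chandra modules of the removal of a first column in Kraft and Procesi \cite{KP}. M\oe glin \cite{Mo} related wave front sets to theta lifts for $p$-adic groups. Some condition like $(\star)$ is needed. For $G'=\Sp(2,\R)$ and $r=1$, there are irreducible genuine principal series of no particular relation to $\sY$ at most infinitesimal characters, and $J_1$ merely fixes the Casimir eigenvalue.

\subsection{}
For unitary representations the hypothesis on the annihilator can be read from the orbit. The \emph{wave front orbits} of an irreducible representation are the real nilpotent orbits that occur in the leading term of its character at the identity \cite{BV}. For an element $e$ of such an orbit, define $G'_1(e)$ as the isometry group of $\ker e/(\ker e\cap\im e)$.

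\begin{thmA}\label{TD}
Let $\pi$ be an irreducible unitary representation of $G'$, or of the metaplectic group if $G'$ is real symplectic. Let $e$ lie in a wave front orbit of $\pi$, and put $r=\rank e$. Suppose that the Lie algebra of $G'_1(e)$ is nonzero and semisimple, with no compact factor. Then $J_r$ kills $\pi$, and the Harish-Chandra module of $\pi$ is $\varepsilon\otimes\eta(\rho)$ for a unique triple $(G,\rho,\varepsilon)$ with $\dim V=r$.
\end{thmA}

We prove this in Section \ref{S53}.

For $G'=\Sp(2n,\R)$ the hypothesis says only that $e$ has a Jordan block of size one. Li's theorem applies when $r<n$. Theorem \ref{TD} also covers, for instance, the Jordan type $(2n-4,2,1,1)$, where $r=2n-4$.

The conclusion of Theorem \ref{TD} is weaker than Li's in two respects. Outside the stable range we do not prove that $\rho$ is unitary, and we do not prove that $\eta(\rho)=\theta(\rho)$. We also do not treat unitary groups or complex groups.

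\section{Theta lifts modulo modules of lower rank}

\subsection{}
In Sections 2--4 all modules are finitely generated. Call a $(\fg',\wtK')$-module \emph{negligible} if its associated variety consists of elements of rank less than $r$. Negligible modules form a Serre subcategory. For submodules $N_1,N_2$ of a module, write $N_1\approx N_2$ if $(N_1+N_2)/(N_1\cap N_2)$ is negligible.

For a $(\fg,\wtK)$-module $M$ put
\[
\cT(M)=(\sY\otimes M)_{\fg,\wtK}.
\]
The functor $\cT$ is right exact, and $\Theta(\rho)=\cT(\rho^*)$.

Filter $\sY$ by half the degree, so that $\Gr\sY=\varsigma\otimes\C[W]$. Then $\fp$ and $\fp'$ act on $\Gr\sY$ by multiplication through $\phi$ and $\phi'$. By the first fundamental theorem of invariant theory, $\cS(\fp')\to\C[W]^{K_\C}$ and $\cS(\fp)\to\C[W]^{K'_\C}$ are onto.

Let $\mu$ be a finite dimensional $\wtK$-module. Then $P(\mu)=\cU(\fg)\otimes_{\cU(\fk)}\mu$ is projective, and $\cT(P(\mu))=(\sY\otimes\mu)^{\wtK}$. Its graded module is finitely generated over $\cS(\fp')$ and is supported in $\phi'(W)$. By Lemma \ref{LA}(i), a subquotient of it is negligible exactly when its associated variety misses $\Omega$.

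\begin{prop}\label{P21}
Let $M$ be a $(\fg,\wtK)$-module with a good filtration.
\begin{enumerate}
\item[(i)] The modules $L_i\cT(M)$ are negligible for $i>0$. Hence $\cT$ is exact modulo negligible modules.
\item[(ii)] There is a good filtration of $\cT(M)$ with $\AV(\cT(M))\subset\phi'(\phi^{-1}(\AV(M)))$ and with an equivariant isomorphism
\[
\phi'^*\Gr\cT(M)\simeq\varsigma\otimes\phi^*\Gr M\qquad\text{on }W^\circ .
\]
\end{enumerate}
In particular, $\cT(M)$ is negligible if and only if $\AV(M)\cap U=\emptyset$.
\end{prop}

\begin{proof}
Choose a resolution $P_\bullet\to M$ by modules $P(\mu_i)$, filtered so that $\Gr P_\bullet$ resolves $\Gr M$. Then $\cT(P_\bullet)$ is a complex of $(\fg',\wtK')$-modules with good filtrations, and
\[
\Gr\cT(P_\bullet)=\bigl(\varsigma\otimes\C[W]\otimes_{\cS(\fp)}\Gr P_\bullet\bigr)^{\wtK}.
\]
Here we ignore the automorphism $-1$ of $\fp$, which does not change the isomorphism class of a graded module. The $i$-th homology of this complex is
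\[
\bigl(\varsigma\otimes\Tor_i^{\cS(\fp)}(\C[W],\Gr M)\bigr)^{\wtK}.
\]
The map $\phi$ is smooth on $W^\circ$, and $\phi'^{-1}(\Omega)=W^\circ$. So the homology vanishes on $\Omega$ for $i>0$.

The spectral sequence of the filtered complex is $\cS(\fp')$-linear. It converges because the filtrations are exhaustive and bounded below. Therefore $\Gr L_i\cT(M)$ is a subquotient of the $i$-th homology. For $i=0$ it is a quotient, and the kernel vanishes on $\Omega$. Since $W^\circ\to\Omega$ is a principal $K_\C$-bundle, (i) and (ii) follow.
\end{proof}

\subsection{}\label{S22}
Suppose $M$ has finite length. The maps $U\leftarrow W^\circ\to\Omega$ are smooth and surjective, and their fibers are orbits of $K'_\C$ and of $K_\C$. Hence the open orbits of $\AV(\cT(M))\cap\Omega$ are the lifts of the open orbits of $\AV(M)\cap U$.

A filtration of $\Gr M$ whose quotients are generically reduced pulls back to a filtration of the same kind. The stabilizer of $w\in W^\circ$ in $K_\C\times K'_\C$ is the graph of $\alpha$. Taking fibers at $w$ in Proposition \ref{P21}(ii), we find that the orbit data of $\cT(M)$ inside $\Omega$ are the theta lifts of the orbit data of $M$ inside $U$.

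\section{Submodules of theta lifts}

\subsection{}
Let $\tau$ be a $\wtK'$-type. Put $\tau_0=\varsigma^{-1}\otimes\tau$, which is a representation of $K'_\C$. Define
\[
L_\tau=\Hom_{\wtK'}(\tau,\sY),\qquad Q_\tau=\Hom_{\fg,\wtK}(L_\tau,\sY),\qquad P'_\tau=\cU(\fg')\otimes_{\cU(\fk')}\tau .
\]
The $(\fg,\wtK)$-module $L_\tau$ is finitely generated, because $\Gr L_\tau=\varsigma\otimes(\C[W]\otimes\tau_0^*)^{K'_\C}$. Evaluation gives a map $\tau\to Q_\tau$, and hence a $(\fg',\wtK')$-map
\[
\iota_\tau\colon P'_\tau\to Q_\tau .
\]

Filter $Q_\tau$ by the order of a homomorphism. Then
\begin{equation}\label{e31}
\Gr Q_\tau\subset\Hom_{\cS(\fp),\wtK}(\Gr L_\tau,\Gr\sY).
\end{equation}
The right side is finitely generated over $\cS(\fp')$. We denote its restriction to $\Omega$ by $\sL_\tau$. The map $\iota_\tau$ is filtered, and $\Gr\iota_\tau$ induces a map $\tau\otimes\mathscr{O}_\Omega\to\sL_\tau$.

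\begin{lemma}\label{L31}
The sheaf $\sL_\tau$ is locally free and $\tau\otimes\mathscr{O}_\Omega\to\sL_\tau$ is onto. Hence the cokernel of $\iota_\tau$ is negligible.

Suppose that $x'=\phi'(w)\in\Omega$ is nilpotent and satisfies $(\star)$. Then this map identifies the fiber of $\sL_\tau$ at $x'$ with the coinvariants of the stabilizer $K'_w\subset K'_\C$ in $\tau_0$.
\end{lemma}

\begin{proof}
We suppress the twists by $\varsigma$. Let $w\in W^\circ$, and let $F$ be the scheme theoretic fiber of $\phi$ through $w$. The fiber of $\phi^*\Gr L_\tau$ at $w$ is $(\C[F]\otimes\tau_0^*)^{K'_\C}$. By Lemma \ref{LA}(iii), $F$ is reduced and $K'_\C w$ is dense in it. So evaluation at $w$ is an injection
\[
(\C[F]\otimes\tau_0^*)^{K'_\C}\hookrightarrow(\tau_0^*)^{K'_w}.
\]
Under $(\star)$ we have $\C[F]=\C[K'_\C w]$, and the injection is bijective.

A map from a coherent sheaf to a vector bundle which is injective on all fibers is the inclusion of a subbundle. So $\phi^*\Gr L_\tau$ is a subbundle of $\tau_0^*\otimes\mathscr{O}$ on $W^\circ$. Its dual descends to $\sL_\tau$, which proves the assertions about $\sL_\tau$. By \eqref{e31}, the graded module of the cokernel of $\iota_\tau$ vanishes on $\Omega$.
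\end{proof}

\subsection{}
The next proposition is the main step.

\begin{prop}\label{P32}
Let $M$ be a $(\fg,\wtK)$-module and let $N$ be a submodule of $\cT(M)$. Then there is a submodule $M_0\subset M$ such that $N\approx\im(\cT(M_0)\to\cT(M))$.
\end{prop}

\begin{proof}
Taking finite sums, we may assume that $N$ is generated by the image of one element
\[
v\in\Hom_{\wtK'}(\tau,\cT(M))=(L_\tau\otimes M)_{\fg,\wtK}.
\]
For $P=P(\mu)$ put $P^\vee=P(\mu^*)$. Then $\Hom_{\fg,\wtK}(P,E)=(E\otimes P^\vee)_{\fg,\wtK}$, naturally in $E$. Under this identification a map of such projectives is replaced by its transpose.

Choose a presentation $P_1\to P_0\to L_\tau\to0$ by such projectives, and put $D=\ker(P_0^\vee\to P_1^\vee)$. Applying $\Hom_{\fg,\wtK}(-,\sY)$ to the presentation gives
\begin{equation}\label{e32}
Q_\tau=\ker\bigl(\cT(P_0^\vee)\to\cT(P_1^\vee)\bigr).
\end{equation}
By Proposition \ref{P21}(i), the image of $\cT(D)$ in $\cT(P_0^\vee)$ is $\approx Q_\tau$. By Lemma \ref{L31}, so is $\iota_\tau(P'_\tau)$.

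Lift $v$ to an element
\[
\tilde v\in(P_0\otimes M)_{\fg,\wtK}=\Hom_{\fg,\wtK}(P_0^\vee,M),
\]
and put $M_0=\tilde v(D)$. The map $\cT(\tilde v)\colon\cT(P_0^\vee)\to\cT(M)$ sends $a\in\Hom_{\fg,\wtK}(P_0,\sY)$ to $(a\otimes1)\tilde v$. For $a\in Q_\tau$ this is $(a\otimes 1)v$. So it carries $\iota_\tau(P'_\tau)$ onto $N$. Since $\cT$ is right exact, it carries the image of $\cT(D)$ onto the image of $\cT(M_0)$. Homomorphisms preserve the relation $\approx$, and the proposition follows.
\end{proof}

\subsection{}\label{S33}
{\it Proof of Theorem \ref{TA}.}
As $U$ is open, it meets $\AV(\rho^*)$ if and only if it contains some $\cO_j$. So (i) follows from Proposition \ref{P21}.

Suppose some $\cO_j$ lies in $U$. Then $\Theta(\rho)$ is not negligible. Since $\rho^*$ is irreducible, Proposition \ref{P32} shows that for every submodule $N$, either $N$ or $\Theta(\rho)/N$ is negligible. Hence exactly one term $\eta(\rho)$ of a composition series is not negligible.

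The open orbits in the associated variety of an irreducible module all have the same Jordan type \cite[Theorem 8.4]{Vo}. So those of $\eta(\rho)$ all lie in $\Omega$, and Section \ref{S22} gives the orbit data.

Let $x_0\in\cO_j\subset U$, and let $x_0'$ be a lift of $x_0$. Any $x'\in\AV(\Theta(\rho))$ has the form $ww^*$ with $x=w^*w\in\AV(\rho^*)$. For $i\ge0$ we have $x'^{\,i+1}=wx^iw^*$, so
\[
\rank x'^{\,i+1}\le\rank x^i\le\rank x_0^i=\rank x_0'^{\,i+1}.
\]
If $\rank x'<r$, the Jordan type of $x'$ is therefore strictly dominated by that of $x'_0$, and its orbit has smaller dimension. This completes the proof of (ii).

For (iii), choose submodules $N_i\subset\Theta(\rho_i)$ which map onto $\eta(\rho_1)\simeq\eta(\rho_2)$. The kernels are negligible. Let $N\subset\cT(\rho_1^*\oplus\rho_2^*)$ be the fiber product of $N_1$ and $N_2$ over this common quotient. It has exactly one non-negligible composition factor, and neither of its two projections is negligible. Take $M_0\subset\rho_1^*\oplus\rho_2^*$ as in Proposition \ref{P32}. Then $M_0$ is a proper submodule which projects onto both summands. So it is the graph of an isomorphism. \qed

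\subsection{}
{\it Proof of Corollary \ref{CB}.}
In the stable range $U=\fp$, and $L_\tau$ has the form $P(\mu)$ by the proof of \cite[Proposition 2.1]{LM}. In the proof of Proposition \ref{P32} we may then take $P_0=L_\tau$ and $P_1=0$. So $D=P_0^\vee$, and $M_0\ne0$ whenever $v\neq0$. Hence no nonzero submodule of $\Theta(\rho)$ is negligible, and the socle is $\eta(\rho)$.

If $\theta(\rho)$ has the stated associated cycle, then it has rank $r$. The factor $\eta(\rho)$ has multiplicity one and is then both the socle and the unique irreducible quotient. So $\Theta(\rho)$ is irreducible. The converse follows from Theorem \ref{TA}. \qed

\section{Exhaustion}

\subsection{}
Write $J=J_r$. Let $Z\subset\fg'$ be the variety of elements of rank at most $r$.

\begin{lemma}\label{L41}
The graded ideal $\Gr J$ is the ideal of all polynomials vanishing on $Z$. If $x'$ has rank $r$, then $Z$ is smooth at $x'$, with conormal space
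\[
\fn(x')=\{\xi\in\fg':\xi x'=0\}.
\]
\end{lemma}

\begin{proof}
Let $H$ be the full complex isometry group of $V$. The ideal $J$ is the kernel of the map from $\cU(\fg')$ to the $H$-invariants in the Weyl algebra of $\Hom(V,V')$. Its graded map is the pullback
\[
\cS(\fg')\to\C[\Hom(V,V')]^H
\]
along $w\mapsto ww^*$, which is onto by the first fundamental theorem. So $\Gr J$ is the kernel of this pullback, and $Z=\Hom(V,V')/\!\!/H$.

The elements of rank $r$ form the free quotient of the set of injective maps. So $Z$ is smooth there, and its tangent space is the image of the differential at $w$. The annihilator of this image is $\{\xi:\xi w=0\}$. Finally $\im w=\im x'$.
\end{proof}

\subsection{}
Fix a nilpotent $x'\in\fp'$ of rank $r$ satisfying $(\star)$. By Lemma \ref{LA}(i), $x'=\phi'(w)$ with $w\in W^\circ$ for exactly one partner $G$. We use that partner below. Since $\im w=\im x'$, the Lie algebra of $K'_w$ is $\fk'_w=\fk'\cap\fn(x')$.

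The maps $\iota_{\varepsilon\otimes\tau}$ combine to a map
\[
\Psi\colon P'_\tau/JP'_\tau\longrightarrow\bigoplus_{\varepsilon\in X(G')}\varepsilon\otimes Q_{\varepsilon\otimes\tau}.
\]

\begin{lemma}\label{L42}
The point $x'$ does not lie in $\AV(\ker\Psi)$.
\end{lemma}

\begin{proof}
Let $\sP$ be the graded module of $P'_\tau/JP'_\tau$ for the quotient filtration. It is a quotient of $\cS(\fp')\otimes\tau$ and is killed by $\Gr J$.

Let $s$ be minus the Cartan involution of $\fg'$. The scheme $Z\cap\fp'$ is the fixed point scheme of $s$ on $Z$, so it is smooth at $x'$. Near $x'$ it therefore equals $\Omega$, and $\sP$ is a coherent sheaf on $\Omega$ there.

We bound the fiber of $\sP$ at $x'$ by a subprincipal symbol argument, in the spirit of \cite[Theorem 8.7]{Vo}. Let $f\in\Gr J$ be homogeneous of degree $d$ and vanish on $\fp'$. Write $f=\sum_if_i\xi_i$ with $\xi_i\in\fk'$, so that $df(x')=\sum_i f_i(x')\xi_i$. Lift $f$ to an element
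\[
\sum_iu_i\xi_i+u\in J,\qquad u_i,u\in\cU_{d-1}(\fg'),
\]
where $u_i$ has symbol $f_i$. Apply this element to $t\in\tau$, take the symbol in degree $d-1$, and evaluate at $x'$. We find that
\[
df(x')\,t+c\,t
\]
vanishes in the fiber of $\sP$, where $c$ is the value at $x'$ of the symbol of $u$. The same element of $J$ kills $1\in\sY$. Evaluating the resulting relation in $\Gr\sY$ at $w$ gives $c=-\varsigma(df(x'))$.

The differentials $df(x')$ of such $f$ span $\fk'_w$. Indeed, each $\xi\in\fk'_w$ equals $dg(x')$ for some $g\in\Gr J$ by Lemma \ref{L41}, and we may use the homogeneous components of $(g-g\circ s)/2$. We conclude that
\begin{equation}\label{e41}
\text{the fiber of $\sP$ at $x'$ is a quotient of }\tau_0/\fk'_w\tau_0 .
\end{equation}

By Lemma \ref{LA}(iii), $K'_w$ has the same component group as $K'_\C$. So
\[
\tau_0/\fk'_w\tau_0=\bigoplus_{\varepsilon}(\varepsilon\otimes\tau_0)_{K'_w}.
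\]
By Lemma \ref{L31} this is the fiber at $x'$ of the vector bundle $\bigoplus_\varepsilon\sL_{\varepsilon\otimes\tau}$. Thus the map $\sP\to\bigoplus_\varepsilon\sL_{\varepsilon\otimes\tau}$ induced by $\Gr\Psi$ is bijective on the fibers at $x'$. Its target is locally free, so it is an isomorphism near $x'$. The lemma follows because $\Gr\ker\Psi\subset\ker\Gr\Psi$.
\end{proof}

\subsection*{Remark}
Let $G'=\Sp(2n,\R)$. The proof of \eqref{e41} also applies when $\tau$ belongs to the cover of $K'$ attached to the other parity of $r$. Then the weights of $\tau_0$ lie in $(\frac12+\mathbb{Z})^n$. By $(\star)$, $\fk'_w$ contains $\mathfrak{gl}_m$ with $m\ge1$, so $\tau_0/\fk'_w\tau_0=0$. Hence a module for that cover cannot be killed by $J$ and have $x'$ in its associated variety.

\subsection{}\label{S43}
{\it Proof of Theorem \ref{TC}.}
By Theorem \ref{TA} the map takes (a) into (b).

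The module $\varepsilon\otimes\eta(\rho)$ determines $G$, because its open orbits lie in the set $\Omega$ attached to $G$. The homomorphism $\alpha$ is trivial on $K'_w$, so the inverse image of $K'_w$ acts on the composition factors of the isotropy representation at $x'$ by $\varepsilon\varsigma$. At a point satisfying $(\star)$ this determines $\varepsilon$. Then $\rho$ is determined by Theorem \ref{TA}(iii). So the map is injective.

Let $\pi$ belong to (b), and let $x'\in\AV(\pi)$ have rank $r$ and satisfy $(\star)$. Choose a $\wtK'$-type $\tau$ of $\pi$ and a surjection $P'_\tau/JP'_\tau\to\pi$. By Lemma \ref{L42}, $\ker\Psi$ does not map onto $\pi$, so it maps to zero. Hence $\varepsilon\otimes\pi$ is a subquotient of $Q_{\varepsilon\otimes\tau}$ for some $\varepsilon$. By \eqref{e32} we can write
\[
\varepsilon\otimes\pi=N_1/N_2,\qquad N_2\subset N_1\subset\cT(P),
\]
with $P$ a finitely generated projective module.

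Attach $M_i\subset P$ to $N_i$ by Proposition \ref{P32}, and put $M=(M_1+M_2)/M_2$. By Proposition \ref{P21}(i), $\cT(M)$ is isomorphic to $\varepsilon\otimes\pi$ in the quotient by negligible modules.

Let $\mathcal{Z}$ be the algebra of $K$-invariants in the center of $\cU(\fg)$. It acts on $M$, and hence on this simple object. By Schur's lemma, some maximal ideal $\mathfrak{z}\subset\mathcal{Z}$ acts on the simple object by zero. So $\cT(M/\mathfrak{z}M)$ is still isomorphic to $\varepsilon\otimes\pi$ modulo negligible modules. The module $M/\mathfrak{z}M$ has finite length by Harish-Chandra's theorem. One of its composition factors $\rho^*$ therefore satisfies $\eta(\rho)\simeq\varepsilon\otimes\pi$. By Theorem \ref{TA}(ii), the triple $(G,\rho,\varepsilon)$ belongs to (a). \qed

\section{Unitary representations}

\subsection{}
Let $\pi$ and $e$ be as in Theorem \ref{TD}. We first show that $J=J_r$ kills $\pi$. The ideal $J$ is stable under $G'$. So for this purpose we may pass to the identity component, and to an irreducible summand of $\pi$ which has $e$ in a wave front orbit.

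Let $I$ be the annihilator of $\pi$. It is primitive, and its variety is the closure of the complex orbit of $e$. By \cite{BV} there is an integer $d$ such that, for $\psi\in C_c^\infty(\fg'_\R)$,
\begin{equation}\label{e51}
\lim_{h\to0}h^d\operatorname{tr}\int\psi(X)\pi(\exp hX)\,dX=\int\hat\psi\,d\mu ,
\qquad \hat\psi(\xi)=\int\psi(X)e^{i\xi(X)}dX .
\end{equation}
Here $\mu$ is a combination of the invariant measures on the wave front orbits. It is positive since $\pi$ is unitary.

Fix an orthonormal basis $X_j$ of $\fg'_\R$ adapted to the Cartan decomposition. For $h>0$ and $\xi\in\fg'^*_\R$ put
\[
\hat x_j=-ih\,d\pi(X_j),\qquad D_\xi=\sum_j(\hat x_j-\xi_j)^2 .
\]
The operator $D_\xi$ is a first order perturbation of Nelson's Laplacian. It is self-adjoint with compact resolvent, and its eigenvectors are smooth. Let $\lambda_h(\xi)$ be its least eigenvalue.

We need vectors concentrated at $e$. Vectors of this kind are used systematically by Nelson and Venkatesh \cite{NV}.

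\begin{lemma}\label{L51}
There are $\delta>0$ and smooth unit vectors $v_h$, for small $h$, such that $\|Av_h\|=O(h^{\delta k})$ for each word $A$ of length $k$ in the operators $\hat x_j-e_j$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Suppose $D_\xi v=\lambda v$ and $\|v\|=1$, with $\xi$ bounded and $\lambda+h=O(t^2)$ for some $t\le1$. Let $n_k$ be the largest value of $\|Av\|$ over words $A$ of length $k$ in the $\hat x_j-\xi_j$. We have
\[
\sum_j\|(\hat x_j-\xi_j)Av\|^2=\lambda\|Av\|^2+\langle[D_\xi,A]v,Av\rangle .
\]
The commutator is $h$ times a bounded combination of words of lengths $k$ and $k+1$. Hence $n_{k+1}^2\le C_kt^2(n_k^2+n_kn_{k+1})$, and so $n_k=O(t^k)$. It therefore suffices to prove that $\lambda_h(e)=O(h^{2\delta})$ for some $\delta\le\frac12$.

\emph{Step 2.} Put $T=\int\psi(X)\pi(\exp hX)\,dX$. As $h\to0$, the rescaled convolution on the group tends to convolution on $\fg'_\R$ in $C_c^\infty$. So \eqref{e51} gives, for Hilbert--Schmidt norms,
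\[
h^d\|T\|^2\to\int|\hat\psi|^2d\mu,\qquad
h^d\sum_j\|(\hat x_j-e_j)T\|^2\to\int|\xi-e|^2|\hat\psi|^2d\mu .
\]
Since $e$ lies in the support of $\mu$, the ratio of the two limits can be made arbitrarily small. Thus $\lambda_h(e)\to0$.

\emph{Step 3.} Choose $\xi$ and a unit vector $v$ minimizing $\langle D_\xi v,v\rangle+|\xi-e|^2$. The minimum tends to $0$ by Step 2, and $D_\xi v=\lambda v$ with $\lambda=\lambda_h(\xi)$. For a unit vector $u$ put $E(u)=(\langle\hat x_ju,u\rangle)_j$.

Varying $\xi$ gives $E(v)-\xi=\xi-e$, so $E(v)\to e$. Comparing $(v,\xi)$ with the pair $(u,\xi+\frac12(E(u)-E(v)))$ gives
\[
\langle(D_\xi-\lambda)u,u\rangle\ge\tfrac12|E(u)-E(v)|^2 .
\]
Take $u$ proportional to $v+ty$, where $y=(\hat x_j-E(v)_j)v$, and let $t\to0$. This yields
\[
2\|y\|^4\le\langle(D_\xi-\lambda)y,y\rangle=\tfrac12\langle[\hat x_j,[D_\xi,\hat x_j]]v,v\rangle=O(h^2).
\]
Summing $\|y\|^2$ over $j$, we obtain $\lambda_h(E)=O(h)$ for $E=E(v)$.

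\emph{Step 4.} Apply elements of $I$ to a lowest eigenvector of $D_E$. By Step 1, $f(E)=O(h^{1/2})$ for every homogeneous $f\in\Gr I$. Near $e$, the real zeros of $\Gr I$ form the real orbit of $e$. By the \L ojasiewicz inequality, $E=g\cdot e+O(h^\delta)$ with $g\to1$, for some $0<\delta\le\frac12$. Translating the eigenvector by $g^{-1}$ gives $\lambda_h(e)=O(h^{2\delta})$.
\end{proof}

\subsection{}
Let $\cU_\hbar$ be the $\C[\hbar]$-algebra generated by $\fg'$ with relations $XY-YX=-i\hbar^2[X,Y]$. It acts on smooth vectors by $X_j\mapsto\hat x_j$, with $\hbar^2=h$. This action kills the Rees ideal $I_\hbar$ of $I$. It is compatible with the antilinear anti-involution $*$ that fixes $\hbar$ and $\fg'_\R$.

Let $\fm$ be the ideal generated by $\hbar$ and the $X_j-e_j$, and let $\widehat{\cU}$ be the $\fm$-adic completion. A real $\mathfrak{sl}_2$-triple through $e$ defines the Kazhdan action of $\C^\times$ and the Slodowy slice $S$. We use the following results of Losev \cite{Lo1,Lo2,Lo3}. The factor $-i$ amounts to rescaling his parameter $\hbar$.
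\begin{enumerate}
\item[(W1)] The symplectic space $[\fg',f]$, where $f$ is the opposite nilpotent element of the triple, lifts equivariantly to a subspace of $\widehat{\cU}$ satisfying the Weyl relations. The algebra $\widehat{\cU}$ is the completed tensor product of the resulting Weyl algebra and its centralizer. The $\C^\times$-finite part of the centralizer is the Rees algebra of the finite $W$-algebra $\cW$, and $\Gr\cW=\C[S]$.
\item[(W2)] For each ideal $B\subset\cU(\fg')$, the closure of $B_\hbar$ in $\widehat{\cU}$ is generated by the Rees ideal of an ideal $B_\dagger\subset\cW$. The ideal $\Gr B_\dagger$ is the image of $\Gr B$ in $\C[S]$.
\item[(W3)] The algebra $\cW/I_\dagger$ is nonzero, finite dimensional and semisimple. If $B_\dagger$ kills one of its simple modules, then $B\subset I$.
\end{enumerate}

The lift in (W1) is built by successive approximation, and each step solves an inhomogeneous linear equation. If the previous steps commute with $*$, this equation is stable under $*$, and we may average a solution with its conjugate. So we may choose the lift to commute with $*$. Then $\cW$ and $\cW/I_\dagger$ inherit $*$.

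\begin{lemma}\label{L52}
Some simple module of $\cW/I_\dagger$ has a positive definite Hermitian form compatible with $*$.
\end{lemma}

\begin{proof}
Suppose not. Then each simple factor of $\cW/I_\dagger$ is either exchanged with another by $*$, or carries the adjoint map of an indefinite form. In a pair of the first kind, $(1,-1)^*(1,-1)=-1$. In a factor of the second kind, $E_{ab}^*E_{ab}=-E_{bb}$ for matrix units attached to orthogonal basis vectors of norms $1$ and $-1$. Therefore
\[
1+\sum_ia_i^*a_i\in I_\dagger
\]
for some $a_i\in\cW$. Let $l$ bound their filtration degrees. Homogenize this relation and approximate it in $\widehat{\cU}$. By (W2), for every $k$ there are $u_i\in\cU_\hbar$ with
\[
\hbar^{2l}+\sum_iu_i^*u_i\in I_\hbar+\fm^k .
\]
Take the expectation in the vectors $v_h$ of Lemma \ref{L51}. This gives $h^l=O(h^{\delta k})$, which is false for $k>l/\delta$.
\end{proof}

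The part of degree two in $\C[S]$ is the centralizer $\mathfrak{q}$ of the triple, and $*$ acts on it as conjugation with respect to $\mathfrak{q}_\R$. The complexified Lie algebra $\fg'_1$ of $G'_1(e)$ is a semisimple ideal of $\mathfrak{q}$. Being perfect, it has a unique lift to a Lie subalgebra of the second filtration step of $\cW$. By uniqueness this lift is stable under $*$.

\begin{lemma}\label{L53}
The ideal $J_\dagger$ is generated by $\fg'_1$.
\end{lemma}

\begin{proof}
Put $\fa=\Gr J_\dagger$, and let $\fm_e\subset\C[S]$ be the ideal of $e$. The Poisson bracket on $\fm_e/\fm_e^2$ is the Lie bracket of the centralizer of $e$.

The slice $S$ is transversal to $Z$. By (W2) and Lemma \ref{L41}, $\fa$ is a graded Poisson ideal, and $\fa/\fa\fm_e=\fn(e)$ as a Lie algebra. In degree two we get $\fa\cap\mathfrak{q}=\fg'_1$. Taking commutators shows that $J_\dagger$ contains the lift of $\fg'_1$.

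The space $\fn(e)$ is the symmetric or exterior square of $\ker e=V'_1\oplus R$, where $R=\ker e\cap\im e$ is the radical of the form on $\ker e$. Thus
\[
\fn(e)=\fg'_1\oplus(V'_1\otimes R)\oplus R^{(2)},
\]
where $R^{(2)}$ is the corresponding square of $R$. We have
\[
[\fg'_1,V'_1\otimes R]=V'_1\otimes R,\qquad [V'_1\otimes R,V'_1\otimes R]=R^{(2)} .
\]
So $\fg'_1$ generates $\fn(e)$ as a Lie ideal. By the graded Nakayama lemma, it generates $\fa$ as a Poisson ideal. The two-sided ideal generated by $\fg'_1$ lies in $J_\dagger$, and its graded ideal is Poisson. Hence the two ideals are equal.
\end{proof}

\subsection{}\label{S53}
{\it Proof of Theorem \ref{TD}.}
Let $M$ be the module given by Lemma \ref{L52}. The real Lie algebra of $G'_1(e)$ acts on $M$ by skew-Hermitian matrices. It is semisimple with no compact factor, so it acts by zero. By Lemma \ref{L53} we have $J_\dagger M=0$, and by (W3) we have $J\subset I$.

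It remains to find an open orbit of $\AV(\pi)$ of rank $r$ satisfying $(\star)$. All the open orbits have the Jordan type of $e$. This suffices unless $G'=\rO(p,q)$. In that case the Sekiguchi image $x'$ of $e$ lies in an open orbit of $\AV(\pi)$ by \cite{SV}, and $G'_1(x')\simeq G'_1(e)$ is noncompact.

For $G'=\Sp(2n,\R)$, the Remark after Lemma \ref{L42} shows that $\pi$ belongs to the cover attached to $r$. Theorem \ref{TC} now applies. \qed

\appendix

\section{The fibers of the moment maps}

For $G=\Sp(2n,\R)$ and $G'=\rO(p,q)$ we have $K_\C=\GL_n$, $K'_\C=\rO_p\times\rO_q$, and
\[
W=M_{p,n}\times M_{q,n},\qquad \phi(A,B)=(A^TA,B^TB),\qquad \phi'(A,B)=AB^T .
\]
For $G=\rO^*(2n)$ and $G'=\Sp(p,q)$, replace $\rO_p\times\rO_q$ by $\Sp_{2p}\times\Sp_{2q}$ and use symplectic forms. Exchanging $G$ and $G'$ exchanges $\phi$ and $\phi'$; see \cite[Table 2]{LM}. In the stable range, statements like the following appear in \cite{NOZ} and \cite[Appendix A]{LM}. We need them over $U$ for pairs of any size.

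\begin{lemma}\label{LA}
\begin{enumerate}
\item[(i)] The rank of $\phi'(w)$ is at most $r$, with equality exactly on $W^\circ$. The map $W^\circ\to\Omega$ is a principal $K_\C$-bundle. The set of elements of rank $r$ in $\fp'$ is the disjoint union of the sets $\Omega$ for the various partners $G$, and each is open in it.
\item[(ii)] The map $\phi$ is smooth on $W^\circ$, and the fibers of $\phi|_{W^\circ}$ are $K'_\C$-orbits.
\item[(iii)] Let $w\in W^\circ$. The scheme $F=\phi^{-1}(\phi(w))$ is reduced, and $K'_\C w$ is dense in it. If $\phi'(w)$ is nilpotent and satisfies $(\star)$, then $\C[F]=\C[K'_\C w]$, and $K'_w\subset K'_\C$ induces an isomorphism of component groups.
\end{enumerate}
\end{lemma}

\begin{proof}
If $w$ is injective, then $w^*$ is onto, and $ww^*$ has rank $r$. Otherwise $ww^*$ has smaller rank. A matrix of rank $r$ in $\fp'$ can be factored in the displayed form, uniquely up to $K_\C$. When $\fp'$ consists of pairs of matrices, the ranks of the two matrices give the signature of $V$. This proves (i).

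The differential of $w\mapsto w^*w$ is onto when $w$ is injective. The statement about fibers in (ii) is Witt's theorem.

For (iii), stratify $F$ by the coranks of the two components. A point of a stratum consists of a kernel, chosen inside the radical of the form $\phi(w)$, and an injective map on the quotient with prescribed Gram matrix. By the smoothness in (ii), the injective maps form a smooth variety of the expected dimension. This gives the following codimensions, relative to the stratum $K'_\C w$.

If $K'_\C=\rO_p\times\rO_q$, the two components are independent. Let $A^TA$ have rank $a$, and put $m=p-2n+a\ge0$. The matrices of corank $c$ have codimension
\[
cm+\tfrac12c(3c-1).
\]
The same formula holds for $B$ with its own value $m'$. For nilpotent $\phi'(w)$ we have $G'_1=\rO(m,m')$.

If $K'_\C=\Sp_{2p}\times\Sp_{2q}$, put $m=2p-2n+a\ge0$. The codimension is
\[
cm+\tfrac12c(3c+1).
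\]

If $K'_\C=\GL_n$, let $\phi(w)$ have rank $a$ as a matrix $AB^T$, and put $m=n-r+a\geq0$. For coranks $c$ and $c'$ the codimension is
\[
(c+c')m+c^2+cc'+c'^2 .
\]
For nilpotent $\phi'(w)$ we have $\dim V'_1=2m$.

In each case the complement of $K'_\C w$ has positive codimension, and under $(\star)$ it has codimension at least two. The orbit has dimension $\dim W-\dim\fp$. So $F$ is a complete intersection in which the orbit is dense. Being Cohen--Macaulay and generically smooth, $F$ is reduced. Under $(\star)$, regular functions on the orbit extend to $F$.

Finally, $K'_w$ is an extension of $\rO_m\times\rO_{m'}$, $\Sp_m\times\Sp_{m'}$ or $\GL_m$ by a unipotent group. This gives the assertion on component groups.
\end{proof}

\end{document}
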